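# The optimal arithmetic condition in Kolmogorov's invariant torus theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in any number of degrees of freedom, the frequency vectors for which Kolmogorov's theorem holds in its original form, with an analytic torus that depends analytically on the perturbation. They are also the vectors for which all Lindstedt series converge. The criterion is a version of the Bruno condition in which shrinking strips of analyticity are replaced by shrinking convex bodies. Outside a set of frequencies of Hausdorff codimension at least two, the same condition is necessary for the mere existence of an analytic torus, and it is the exact condition for local analytic linearization of flows on $\mathbb T^n$. This extends Yoccoz's optimality theorem to higher dimensions.

## 1. Introduction

Throughout, $n\ge2$, $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$, and $|\cdot|$ is the Euclidean norm. The vector $\omega\in\mathbb R^n$ satisfies $k\cdot\omega\ne0$ for all $k\in\mathbb Z^n\setminus\{0\}$. We write $L=\omega\cdot\partial_\theta$, and $\langle\cdot\rangle$ for the mean over $\mathbb T^n$. Put
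$$R_\nu=\{k\in\mathbb Z^n\setminus\{0\}:\ |k\cdot\omega|\le \exp(-2^\nu)\},\qquad N_\nu=\min_{k\in R_\nu}|k|.$$
The Bruno condition is $\int_1^\infty N^{-2}\log^+\max_{0<|k|\le N}|k\cdot\omega|^{-1}\,dN<\infty$. By Fubini's theorem it is equivalent to $\sum_\nu 2^\nu/N_\nu<\infty$.

### Previous results

Kolmogorov [Ko] proved that Diophantine invariant tori persist and depend analytically on the perturbation parameter. In particular their Lindstedt series converge; see also Moser [Mo]. The Bruno condition suffices (Rüssmann [Rü]; see also Pöschel [Pö]). Féjoz's account of the theorem [Fé] closes with the issue of the optimal arithmetic condition.

For $n=2$ the Bruno condition is optimal. Yoccoz [Yo] proved this for circle diffeomorphisms near a rotation, and Bounemoura [Bo] deduced it for Hamiltonians.

For $n\ge3$ only much weaker necessary conditions were known [Be, Bo]. Moreover, the Bruno condition is not necessary for linearization. This was shown for skew products by Krikorian, Wang, You and Zhou [KWYZ], and for general torus diffeomorphisms by Argentieri and Corsi [AC], who let the loss of analyticity depend on the direction. The optimal condition is stated as an open problem in [AC] and in [CLGMM].

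### Results

**Definition.** The vector $\omega$ satisfies the *convex Bruno condition* (CB) if, for every $s>0$, there are $\nu_0$ and seminorms $s|\cdot|\ge p_{\nu_0}\ge p_{\nu_0+1}\ge\cdots$ on $\mathbb R^n$ such that
$$p_\nu(k)-p_{\nu+1}(k)\ge 2^\nu\qquad\text{for all }k\in R_\nu,\ \nu\ge\nu_0 .$$

If the $p_\nu$ are required to be multiples of $|\cdot|$, this is exactly the Bruno condition.

Let $\mathcal D_s=\{(\theta,r):|\operatorname{Im}\theta|<s,\ |r|<s\}$. A holomorphic map is *real* if it commutes with complex conjugation. An *$\omega$-torus* of a real Hamiltonian $H(\theta,r)$ is a real analytic map $\theta\mapsto(\theta+u(\theta),w(\theta))$, with $\mathrm{id}+u$ a diffeomorphism of $\mathbb T^n$, which carries the flow $\theta+t\omega$ to the flow of $H$.

Put $H_0=\omega\cdot r+\frac12|r|^2$. The *Lindstedt series* of $H_0-\varepsilon V(\theta)$ is the formal solution $u=\sum_{d\ge1}\varepsilon^du^{(d)}$, with analytic coefficients, of
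$$L^2u=\varepsilon\nabla V(\theta+u),\qquad\langle u\rangle=0. \tag{1}$$
It is unique if it exists.

**Theorem A.** *For every $n\ge2$ and every nonresonant $\omega$, the following are equivalent.*

*(i) $\omega$ satisfies (CB).*

*(ii) Kolmogorov's theorem holds at $\omega$, in the following sense. Let $s>0$, and let $K=c+\omega\cdot r+O(r^2)$ be real, holomorphic and bounded on $\mathcal D_s$, with $\langle\partial_r^2K(\cdot,0)\rangle$ invertible. Then every real $H$ uniformly close to $K$ on $\mathcal D_s$ has an $\omega$-torus. This torus is holomorphic on a fixed strip, equals $(\theta,0)$ for $H=K$, and depends holomorphically on $H$ in a complex ball around $K$.*

*(iii) For every real analytic $V$, the Lindstedt series exists and converges uniformly on $\mathbb T^n$ for some $\varepsilon\neq0$.*

The second theorem assumes nothing about dependence on parameters. Say that $\omega$ has *simple resonances* if, for all large $\nu$, the vectors $k\in R_\nu$ with $|k|\le4^\nu$ are collinear. Say that a vector field $X$ on $\mathbb T^n$ *has rotation vector* $\omega$ if $\int X\,d\mu=\omega$ for some invariant probability $\mu$.

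**Theorem B.** *Condition (CB) implies each of the following statements. If $\omega$ has simple resonances, each of them is equivalent to (CB).*

*(iv) For every $s>0$, every real $H$ close enough to $H_0$ on $\mathcal D_s$ has an $\omega$-torus.*

*(v) For every $s>0$, every real vector field with rotation vector $\omega$ that is close enough to $\omega$ on $|\operatorname{Im}\theta|<s$ is conjugate to $\omega$ by an analytic diffeomorphism homotopic to the identity.*

For $n=2$ every $\omega$ has simple resonances, by Cramer's rule. In general, an exceptional $\omega$ lies, for infinitely many $\nu$, within $C^\nu\exp(-2^\nu)$ of one of at most $C^\nu$ subspaces of codimension two. So the exceptional set has Hausdorff dimension at most $n-2$.

By contrast, (CB) fails on a set of dimension at least $n-1$. Indeed it forces $2^\nu/N_\nu\to0$, which fails whenever $\omega_1/\omega_2$ is a sufficiently Liouville number.

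For the exceptional vectors I do not prove that (iv) or (v) implies (CB). Theorem A has no exceptions.

**Proposition C.** *For $n=2$, (CB) is the Bruno condition. For $n\ge3$ there are two non-Bruno vectors with simple resonances, whose strongly resonant integer vectors have comparable lengths and comparable divisors, such that one satisfies (CB) and the other does not.*

The main new content is necessity. Sufficiency uses a direction-dependent loss of analyticity, an idea due to [AC]. The proof of (iii)⇒(i) starts from the positivity known for the semistandard map [Da, CM] and builds the seminorms out of the solution itself. The proof of (v)⇒(i) is a surgery in several complex variables, modelled on Yoccoz's inverse renormalization.

**Notation.** $B(\rho)$ is the closed ball of radius $\rho$ about $0$ in $\mathbb R^n$. For a compact convex set $D$, $h_D$ is its support function, and $\mathcal T(D)=\{z\in\mathbb C^n/2\pi\mathbb Z^n:\operatorname{Im}z\in D\}$.

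## 2. Arithmetic reductions

A *system* is a sequence $(E_j,t_j)$ with $E_j\subset\mathbb R^n$ and $t_j>0$. Its *size*, in $[0,\infty]$, is the infimum of those $s$ for which there are $j_0$ and seminorms $s|\cdot|\ge p_{j_0}\ge p_{j_0+1}\ge\cdots$ with $p_j-p_{j+1}\ge t_j$ on $E_j$ for all $j\ge j_0$. Thus (CB) says that $(R_\nu,2^\nu)$ has size zero.

The following facts are immediate.

- Deleting finitely many terms, or terms with $E_j=\emptyset$, does not change the size.
- Multiplying all $t_j$ by a constant multiplies the size by that constant.
- The size of $(E_j\cup E_j',t_j)$ is at most the sum of the two sizes, because seminorms can be added.
- If $\sum_j t_j/\inf_{E_j}|k|<\infty$, the size is zero.

Let $S_\nu=R_\nu\setminus R_{\nu+1}$ and $E_\nu=\{k\in S_\nu:|k|\le4^\nu\}$.

**Lemma 1.** *(a) Condition (CB) holds if and only if $(E_\nu,2^\nu)$ has size zero.*

*(b) If (CB) fails, there are levels $\nu_j$ with $\nu_{j+1}>4n\nu_j$ and $E_{\nu_j}\ne\emptyset$ such that $(E_{\nu_j},2^{\nu_j})$ has positive size.*

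*Proof.* (a) One direction follows from $E_\nu\subset R_\nu$. For the other, $(S_\nu\setminus E_\nu,2^\nu)$ has size zero by the last fact above. If seminorms $p_\nu$ work for $(S_\nu,2^\nu)$, then the seminorms $\sum_{i\ge0}2^{-i}p_{\nu+i}$ work for $(R_\nu,2^\nu)$, since $R_\nu=\bigcup_{i\ge 0}S_{\nu+i}$.

(b) Call $\nu$ active if $E_\nu\ne\emptyset$. We claim that, for large $\nu$, the interval $[\nu,4n\nu]$ contains fewer than $2n$ active levels.

Otherwise pick $k_i\in E_{\mu_i}$ for $1\le i\le n$, with $\mu_i$ in this interval and $\mu_{i+1}\ge\mu_i+2$. All minors of $(k_1,\dots,k_n)$ are bounded by $C^\nu$. If the $k_i$ are independent, Cramer's rule gives $|\omega|\le C^\nu\exp(-2^\nu)$. If they are dependent, take an integer relation with coefficients bounded by $C^\nu$, and let $i$ be the first index occurring in it. Then
$$\exp(-2^{\mu_i+1})<|k_i\cdot\omega|\le nC^\nu\exp(-2^{\mu_i+2}).$$
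Both alternatives are impossible for large $\nu$, which proves the claim.

Now enumerate the active levels and split them into $2n$ classes according to their index modulo $2n$. Each class eventually has the required growth, and one of them has positive size. ∎

## 3. Sufficiency

### (i) implies (ii)

We may assume $s\le1$. Take seminorms $p_\nu\le(s/60)|\cdot|$ from (CB), and put
$$q_{2\nu}=30p_\nu,\qquad q_{2\nu+1}=15(p_\nu+p_{\nu+1}),\qquad\tau_j=2^{j/2}.$$
For $k\in R_{\lfloor j/2\rfloor}$ we have $q_j(k)-q_{j+1}(k)\ge10\tau_j$. For all other $k\neq0$ we have $|k\cdot\omega|\ge e^{-\tau_j}$.

Let $Q_j$ be the compact convex set with support function $q_j$. Put $\sigma_j=2^{-j}$ and $a_j=s/4+12\sigma_j$. For $0\le m\le6$ define
$$U_j^m=\{\operatorname{dist}(\operatorname{Im}\theta,Q_j)<a_j-m\sigma_j,\ \ |r|<a_j-m\sigma_j\}.$$
For large $j$ we have $\mathcal D_{s/4}\subset U^0_{j+1}\subset U_j^6\subset U_j^0\subset\mathcal D_s$. We write $x\lesssim y$ for $x\le C\sigma_j^{-C}y$, with $C$ independent of $j$.

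If $f(\theta)$ is holomorphic and bounded by $M$ on $U_j^m$, with $m\le5$, its Fourier coefficients satisfy
$$|f_k|\le M\exp\big(-q_j(k)-(a_j-m\sigma_j)|k|\big).$$
Let $f^\flat$ be the part of the Fourier series indexed by $R_{\lfloor j/2\rfloor}$. Dividing the other nonconstant terms by $ik\cdot\omega$ gives $f=\langle f\rangle+Lf^\sharp+f^\flat$, where
$$|f^\sharp|\lesssim e^{\tau_j}M\ \text{ on }U_j^{m+1},\qquad |f^\flat|\lesssim e^{-10\tau_j}M\ \text{ on }U_{j+1}^0. \tag{2}$$

We now run Kolmogorov's iteration. Suppose that on $U_j^0$
$$H_j=K_j+f(\theta)+g(\theta)\cdot r,\qquad |f|,|g|\le e^{-10\tau_j},$$
where $K_j=c_j+\omega\cdot r+O(r^2)$ lies in a small fixed neighbourhood of $K$. Let $A=\partial_r^2K_j(\cdot,0)$, and put
$$\xi=\langle A\rangle^{-1}\langle g-A\nabla f^\sharp\rangle,\qquad \tilde g=g-A(\xi+\nabla f^\sharp).$$
Then $\langle\tilde g\rangle=0$, and $|\tilde g|\lesssim e^{-9\tau_j}$ on $U_j^2$.

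Let $Y$ be the symplectic vector field with local Hamiltonian $\xi\cdot\theta+f^\sharp+\tilde g^\sharp\cdot r$. By (2) and Cauchy's estimates, $|Y|\lesssim e^{-8\tau_j}$ on $U_j^4$. So its time-one map $\Phi_j$ sends $U_j^6$ into $U_j^5$. The derivative of $K_j$ along $Y$ is
$$YK_j=-\xi\cdot\omega-Lf^\sharp-\big(L\tilde g^\sharp+A(\xi+\nabla f^\sharp)\big)\cdot r+O(r^2).$$
Taylor's formula therefore gives
$$H_j\circ\Phi_j=K_j+\text{const}+f^\flat+\tilde g^\flat\cdot r+O(r^2)+\mathcal E,\qquad|\mathcal E|\lesssim e^{-16\tau_j}.$$

By (2), $|f^\flat|,|\tilde g^\flat|\lesssim e^{-19\tau_j}$ on $U^0_{j+1}$. Since $10\tau_{j+1}<15\tau_j$, the Hamiltonian $H_{j+1}=H_j\circ\Phi_j$ satisfies the same hypothesis with $j+1$ in place of $j$, provided $j$ is large. Also $|K_{j+1}-K_j|\lesssim e^{-8\tau_j}$.

Start at a large index $j_0$, with $H$ close to $K$. All the $K_j$ then stay close to $K$. The $C^1$ norms of $\Phi_j-\mathrm{id}$ have a small sum. Hence $\Phi_{j_0}\circ\dots\circ\Phi_j$ converges on $\mathcal D_{s/4}$ to a symplectic map $\Psi$, close to the identity, with $H\circ\Psi=\text{const}+\omega\cdot r+O(r^2)$.

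The required torus is $\Psi(\cdot,0)$. Every step is holomorphic in $H$, preserves reality, and is trivial for $H=K$. ∎

### (ii) implies (iii) and (iv)

Statement (iv) is a special case of (ii). For (iii), apply (ii) to $H_0-\varepsilon V$, translate $\theta$ so that $\langle u\rangle=0$, and expand in $\varepsilon$. ∎

### (iv) implies (v)

We use the uniqueness of invariant Lagrangian graphs, in the spirit of [Bo]. Let $X$ be as in (v), with invariant measure $\mu$. By (iv), $H=X(\theta)\cdot r+\frac12|r|^2$ has an $\omega$-torus.

The symplectic form pulls back to an exact form that is invariant under a minimal linear flow, so the pullback vanishes. The torus is therefore the graph of some $\zeta=c+\nabla S$, and $H$ is equal to a constant $E$ on it.

Integrating $E=X\cdot\zeta+\frac12|\zeta|^2$ against $\mu$ gives
$$E=c\cdot\omega+\tfrac12\textstyle\int|\zeta|^2d\mu.$$
The field $X+\zeta$ is conjugate to $\omega$ by $\mathrm{id}+u$, so it has an invariant probability $\mu'$ with full support and rotation vector $\omega$. Integrating $E=(X+\zeta)\cdot\zeta-\frac12|\zeta|^2$ against $\mu'$ gives
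$$E=c\cdot\omega-\tfrac12\textstyle\int|\zeta|^2d\mu'.$$
Hence $\zeta=0$, and $\mathrm{id}+u$ linearizes $X$. ∎

## 4. Necessity in Theorem A: (iii) implies (i)

Assume that (iii) holds and (CB) fails. Take the levels of Lemma 1(b) and put $t_j=2^{\nu_j}$, so that $t_{j+1}>t_j^{4n}$.

Cover $\mathbb R^n$ by finitely many closed circular cones of half-angle $\pi/12$. For one of them, $\Gamma'$, the system $(F_j,t_j)$ with $F_j=E_{\nu_j}\cap\Gamma'$ has positive size. Fix $s>0$ such that this size exceeds $10s$.

Let $e$ be the unit axis of $\Gamma'$, and let $\Gamma$ be the cone with axis $e$ and half-angle $\pi/6$. Then
$$x\cdot y\ge\tfrac12|x||y|\qquad(x,y\in\Gamma). \tag{3}$$
Put $\Gamma_{\mathbb Z}=\Gamma\cap\mathbb Z^n\setminus\{0\}$ and $V^+=\sum_{m\in\Gamma_{\mathbb Z}}\exp(-s|m|+im\cdot\theta)$.

**Step 1: from real potentials to $V^+$.** For $\varphi\in\mathbb R$, the potential $V_\varphi=2\operatorname{Re}(e^{i\varphi}V^+)$ on $\mathbb T^n$ is real analytic. Let $u_\varphi^{(d)}$ be its Lindstedt coefficients. By induction in (1), $u_\varphi^{(d)}$ is a trigonometric polynomial of degree at most $d$ in $\varphi$. Its coefficient of $e^{id\varphi}$ is the $d$-th Lindstedt coefficient $u_+^{(d)}$ of $V^+$.

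For $M\in\mathbb N$, consider the closed set of $\varphi$ such that, for every $d$, all Fourier coefficients of $u_\varphi^{(d)}$ are bounded by $M^d$. By (iii) these sets cover the circle. By Baire's theorem one of them contains an arc.

A trigonometric polynomial of degree $d$ that is bounded by $1$ on a fixed arc is bounded by $C^d$ on the circle. This is the Bernstein–Walsh inequality; for its use with small divisors see [PM]. Hence all Fourier coefficients of $u_+^{(d)}$ are bounded by $(CM)^d$.

Fix $\varepsilon=1/(2CM)$, and let $U_k$ be the sum over $d$ of the $k$-th Fourier coefficients of $i\varepsilon^du_+^{(d)}$. Then $|U_k|\le1$.

**Step 2: positivity.** With $U=\sum_k U_ke^{ik\cdot\theta}$, equation (1) for $V^+$ reads
$$(k\cdot\omega)^2U_k=\varepsilon\sum_{m\in\Gamma_{\mathbb Z}}m\,e^{-s|m|}\,\big[\exp(m\cdot U)\big]_{k-m},$$
where the brackets denote a Fourier coefficient. By induction on the order in $\varepsilon$, and by (3), $U_k$ vanishes unless $k\in\Gamma_{\mathbb Z}$. For $k\in\Gamma_{\mathbb Z}$ the same induction shows that the expanded right side is a finite sum of vectors in $\Gamma$. It is nonzero, because of the term $m=k$.

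Suppose that $k=m+\sum_il_ik_i$, where $m\in\Gamma_{\mathbb Z}$, the $k_i\in\Gamma_{\mathbb Z}$ are distinct, and the $l_i$ are integers with $0\le l_i\le|m|$. Take the inner product with $e$ and keep only the term $\prod_i(m\cdot U_{k_i})^{l_i}/l_i!$. Using (3) and $l_i!\le|m|^{l_i}$, we obtain
$$|U_k|\ge\frac{\varepsilon\,e^{-s|m|}}{2(k\cdot\omega)^2}\prod_i\Big(\frac{|U_{k_i}|}2\Big)^{l_i}. \tag{4}$$

**Step 3: sublinear functions.** Put $c_k=s+\log(2/|U_k|)>0$. For given $j$, let $k_i$ run through $F_1\cup\dots\cup F_{j-1}$. For $\xi\in\Gamma$ define
$$P_j(\xi)=\inf\Big\{s|\xi_0|+\sum_ix_ic_{k_i}:\ \xi=\xi_0+\sum_ix_ik_i,\ \ \xi_0\in\Gamma,\ x_i\ge0\Big\}.$$
These functions are convex and positively homogeneous, and $0\le P_{j+1}\le P_j\le s|\cdot|$.

Let $k\in F_j$, and take any decomposition $k=\xi_0+\sum x_ik_i$ as above. Set
$$l_i=\lfloor x_i(1-1/|k_i|)\rfloor,\qquad m=k-\sum l_ik_i=\xi_0+\sum(x_i-l_i)k_i.$$
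Then $m\in\Gamma\cap\mathbb Z^n$. By (3), $|m|\ge(x_i-l_i)|k_i|\ge x_i\ge l_i$ and $|m|\ge|\xi_0|$. In particular $m\ne0$. Also
$$|m|\le|\xi_0|+\sum x_i+\sum|k_i|.$$
Since $|U_{k_i}|\le1$ and $|k\cdot\omega|\le e^{-t_j}$, inequality (4) gives
$$c_k\le s|\xi_0|+\sum x_ic_{k_i}-2t_j+\Big(s+\log\frac4\varepsilon+s\sum|k_i|\Big).$$

The last bracket is at most $t_j$ for large $j$, because $\sum|k_i|\le(3t_{j-1}^2)^{n+1}=o(t_j)$. Taking the infimum over decompositions, we get
$$P_{j+1}(k)\le c_k\le P_j(k)-t_j\qquad(k\in F_j). \tag{5}$$

**Step 4: seminorms.** For $\xi\in\mathbb R^n$ let
$$\tilde P_j(\xi)=\sup\{y\cdot\xi:\ |y|\le5s,\ \ y\cdot x\le P_j(x)\text{ for all }x\in\Gamma\}.$$
If $\xi\in\Gamma'$ is a unit vector, then $\xi+B(1/4)\subset\Gamma$. Since $0\le P_j\le s|\cdot|$, any subgradient of $P_j$ at $\xi$ has norm at most $5s$. Thus $\tilde P_j=P_j$ on $\Gamma'$.

The seminorms $p_j(\xi)=\tilde P_j(\xi)+\tilde P_j(-\xi)$ decrease with $j$ and are bounded by $10s|\cdot|$. By (5), they show that $(F_j,t_j)$ has size at most $10s$. This contradicts the choice of $s$ and proves Theorem A. ∎

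## 5. Necessity in Theorem B: (v) implies (i)

Assume that $\omega$ has simple resonances and that (CB) fails. In Lemma 1(b), for large $j$, the set $E_{\nu_j}$ consists of multiples of one primitive vector $k_j$. A gain $t_j=2^{\nu_j}$ at $k_j$ implies at least that gain at its nonzero integer multiples. So the system $(\{k_j\},t_j)$ has positive size, and
$$|k_j|\le t_j^2,\qquad e^{-3t_j}\le|k_j\cdot\omega|\le e^{-t_j},\qquad t_{j+1}\ge t_j^4. \tag{6}$$
This is the only place where simple resonances are used.

We may also assume $|k_j|\ge4^j$. This is clear if $|k_j|\ge t_j$ for all large $j$. Otherwise take a sparse subsequence on which $|k_j|<t_j$; any such sequence has size at least $1$.

We first construct a collapsing sequence of convex bodies $D_j$. We then show that a vector field very close to $\omega$ on $\mathcal T(D_{j+1})$ is conjugate to one that extends to $\mathcal T(D_j)$.

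### 5.1 Collapsing convex bodies

Given $k,v\in\mathbb R^n$ with $k\cdot v=1$, and $c>0$, let $[x]_c$ be the point of $[-c,c]$ nearest to $x$. Put
$$\pi(y)=y-\big(k\cdot y-[k\cdot y]_c\big)v.$$
This is the retraction along $v$ onto the slab $|k\cdot y|\le c$.

**Lemma 2.** *There is $s>0$ with the following property. There is a subsequence of $(k_j,t_j)$, starting as late as we wish and renumbered from $1$, together with symmetric compact convex sets $D_j\subset B(1)$, vectors $v_j$ and numbers $c_j\ge10$, such that*
$$k_j\cdot v_j=1,\quad|v_j|\le\frac2{|k_j|},\quad h_{D_j}(k_j)\le c_j+\frac{t_j}4,\quad \pi_j(D_j)+B\Big(\frac{10}{|k_j|}\Big)\subset D_{j+1}. \tag{7}$$
*Here $\pi_j$ is the retraction defined by $k_j,v_j,c_j$. Moreover $B(s)\subset D_1$, and the inradius of $D_j$ tends to $0$.*

*Proof.* **Choice of directions.** Let $\Sigma$ be the set of unit vectors $e$ such that, for every neighbourhood of $e$, the indices $j$ with $k_j/|k_j|$ in that neighbourhood form a system of positive size. By subadditivity, the indices whose direction lies in a compact set disjoint from $\Sigma$ form a system of size zero. In particular $\Sigma\neq\emptyset$.

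Choose a basis $e_1,\dots,e_m\in\Sigma$ of $F=\operatorname{span}\Sigma$. Let $P_a$ be the orthogonal projection onto $e_a^\perp$. The restriction of $P_m\cdots P_1$ to $F$ has norm $q<1$, because a vector whose length is preserved is orthogonal to every $e_a$. Fix $\mu>0$ with
$$q':=q+(1+6\mu)^m-1<1.$$

Let $J_a$ be the set of $j$ for which $k_j=M_j(e_a+x_j)$, with $M_j>0$, $x_j\perp e_a$ and $|x_j|\le\mu$. Its size $g_a$ is positive. For every $\epsilon>0$, the subset $J_a(\epsilon)$ on which $\operatorname{dist}(x_j,F)\le\epsilon$ has the same size, since the discarded indices have size zero. Fix $s\le1/9$ with $36s<\min_ag_a$.

For a convex body $C$, let $\ell(C)$ be the largest length of the $F$-component of a point of $C$. Start with $C=B(s)$, and perform the following round for $a=1,\dots,m,1,\dots,m,\dots$. At the start of each round we will have $\ell(C)\le2s$, and the $F^\perp$-components of points of $C$ will have length at most $s$.

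**One round.** Put $\ell=\ell(C)$, $Y=P_aC$, $\vartheta=2\mu\ell$ and $\epsilon=\mu\ell/s$. Then $|x_j\cdot y|\le\vartheta$ for $j\in J_a(\epsilon)$ and $y\in Y$.

Enlarge $C$ to the cylinder $Y+[-\ell,\ell]e_a$, which lies in $B(3s)$. Go through the indices $j\in J_a(\epsilon)$ in increasing order, starting from a large one beyond all those already used. At index $j$, replace the current body $C_j$ by
$$C_j'=C_j\cap\{|k_j\cdot y|\le c_j^0\},\qquad c_j^0=\max\big(h_{C_j}(k_j)-t_j/12,\ 2\vartheta M_j\big).$$
Stop after the first index at which $c_j^0=2\vartheta M_j$.

All these bodies contain $Y+[-\vartheta,\vartheta]e_a$. Put $v_j=e_a/M_j$. The retraction along $v_j$ onto the slab moves each point of $C_j$ along the segment that joins it to its projection on $Y$. So it maps $C_j$ onto $C_j'$.

The round must stop. Otherwise the seminorms $12h_{C_j}$ would give $g_a\le36s$. The last body lies in $Y+[-3\vartheta,3\vartheta]e_a$, and we take this set as the next $C$.

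**Conclusion.** A round applies $P_a$ and adds a segment in $F$ of half-length $6\mu\ell$. During a cycle of $m$ rounds, $\ell$ therefore grows by a factor at most $(1+6\mu)^m<2$. At the end of the cycle it has been multiplied by at most $q'$. Hence $\ell\le2s$ throughout, and $\ell\to0$.

Renumber the indices used. Then $C_j'\subset C_{j+1}$ for all $j$. Put
$$\lambda_j=\prod_{i<j}(1+|k_i|^{-1/2})\le3,\qquad D_j=\lambda_jC_j,\qquad c_j=\lambda_jc_j^0.$$
Within one round, all bodies contain a fixed ball, and $c_j^0\ge\vartheta|k_j|$. If each round starts late enough, we thus have $c_j\ge10$ and $\lambda_jC_j'+B(10/|k_j|)\subset\lambda_{j+1}C_j'$. This gives (7). ∎

### 5.2 A gluing lemma

The next lemma is a quantitative form of the Cartan-type splitting of maps close to the identity; compare Forstnerič [Fo].

Let $D\subset B(1)$ be symmetric, compact and convex. Let $\eta$ be a real-valued $1$-Lipschitz function on $\mathbb C^n/2\pi\mathbb Z^n$ with $\eta(\bar z)=\eta(z)$. Put $\mathcal T_\rho=\{\operatorname{dist}(\operatorname{Im}z,D)<\rho\}$ and
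$$U^-_\rho=\mathcal T_\rho\cap\{\eta<\rho\},\qquad U^+_\rho=\mathcal T_\rho\cap\{\eta>-\rho\},\qquad U^0_\rho=U^-_\rho\cap U^+_\rho .$$
Each of these sets contains the $d$-neighbourhood of the corresponding set with index $\rho-d$.

**Lemma 3.** *There is $C_0=C_0(n)$ with the following property. Let $\sigma\le1/C_0$, and let $\gamma$ be real holomorphic on $U^0_{3\sigma}$ with $|\gamma-\mathrm{id}|\le\delta\le\sigma^{2C_0}$. Then there are real holomorphic maps $\alpha$ on $U^-_{2\sigma}$ and $\beta$ on $U^+_{2\sigma}$, both within $\sigma^{-C_0}\delta$ of the identity, such that $\gamma\circ\beta=\alpha$ on $U^0_{2\sigma}$.*

*Proof.* We first solve the additive problem. Let $g$ be real, holomorphic and bounded on $U^0_\rho$, where $2\sigma\le\rho\le3\sigma$. Put $\chi=\frac12+[\eta/\sigma]_{1/2}$. The form $g\,\bar\partial\chi$, extended by zero, is $\bar\partial$-closed on $\mathcal T_\rho$ and bounded by $C\sigma^{-1}\sup|g|$.

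On a bounded pseudoconvex domain in $\mathbb C^n$, the equation $\bar\partial u=f$ for a closed $(0,1)$-form $f$ has a solution with $\|u\|_{L^2}\le C\|f\|_{L^2}$, where $C$ depends only on the diameter [Hö]. The coordinates $e^{iz_1},\dots,e^{iz_n}$ identify $\mathcal T_\rho$ with such a domain, with uniformly bounded diameter and distortion. Solve $\bar\partial u=g\,\bar\partial\chi$ in this way.

Then $a=\chi g-u$ is holomorphic on $U_\rho^-$, $b=(\chi-1)g-u$ is holomorphic on $U^+_\rho$, and $a-b=g$. Averaging with the conjugate functions makes $a$ and $b$ real. By the mean value inequality, they are bounded by $C\sigma^{-1}d^{-n}\sup|g|$ on $U^-_{\rho-d}$ and $U^+_{\rho-d}$ respectively.

Now put $\rho_i=2\sigma+2^{-i}\sigma$, $d_i=(\rho_i-\rho_{i+1})/4$ and $\gamma_0=\gamma$. Suppose that $\gamma_i=\mathrm{id}+g_i$ on $U^0_{\rho_i}$, with $|g_i|\le\delta_i$. Split $g_i=a_i-b_i$ as above, with bound $\delta_i'=C\sigma^{-1}d_i^{-n}\delta_i$ after shrinking by $d_i$.

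If $\delta_i'/d_i$ is small, the contraction principle and Cauchy's estimates show that
$$\gamma_{i+1}=(\mathrm{id}+a_i)^{-1}\circ\gamma_i\circ(\mathrm{id}+b_i)$$
is defined on $U^0_{\rho_{i+1}}$, and that one can take
$$\delta_{i+1}=C\delta_i'^2/d_i\le C\sigma^{-2n-3}2^{(2n+1)i}\delta_i^2.$$
For $C_0$ large, this recursion converges quadratically, the ratios $\delta_i'/d_i$ have a small sum, and $\sum\delta_i'\le\sigma^{-C_0}\delta$. The limits of $(\mathrm{id}+a_0)\circ\dots\circ(\mathrm{id}+a_i)$ and $(\mathrm{id}+b_0)\circ\dots\circ(\mathrm{id}+b_i)$ are the required maps $\alpha$ and $\beta$. ∎

### 5.3 The surgery

Fix an index $j$ in Lemma 2 and drop it from the notation. Write $D'=D_{j+1}$ and $\kappa=k\cdot\omega$. We take $t$ larger than a constant that depends only on $n$ and $|\omega|$. Put
$$b=e^{-c},\qquad W=e^{ik\cdot z},\qquad w=\frac{W+b}{1+bW},\qquad\Lambda=\frac{1+b^2+b(W+W^{-1})}{1-b^2}.$$
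A direct computation gives
$$\frac{d\log w}{d\log W}=\frac1\Lambda=\frac{(1-b/w)(1-bw)}{1-b^2}. \tag{8}$$

Our model is the entire real vector field
$$X^0=\omega+\kappa(\Lambda-1)v.$$
Along its orbits, $\dot w=i\kappa w$. The values $w=b$ and $w=1/b$ correspond to $W=0$ and $W=\infty$, so they are never taken. Hence:

$(*)$ *No orbit of $X^0$ with $|w|=b^{\pm1}$ is defined for all real times.*

Put
$$\Delta=\big|\log|w|\big|-c,\qquad \eta=\frac{[\Delta]_1}{5|k|},\qquad\sigma=e^{-5t}.$$
By (8), $|1/\Lambda|\le5$ wherever $\Delta\le1$. So $\eta$ is $1$-Lipschitz. It is invariant under complex conjugation and under the real flow of $X^0$. We use the sets $U^\pm_\rho$ and $U^0_\rho$ of §5.2 for this $\eta$ and $D$. On $\mathbb T^n$ we have $\eta=-1/(5|k|)<-\sigma$.

**Lemma 4.** *Let $G$ be a real holomorphic vector field near $\mathcal T(D')$ with $|G-\omega|\le e^{-t^2}$. Then there is a real holomorphic vector field $X$ on $\mathcal T_\sigma$ with $|X-\omega|\le e^{-t/2}$, and there are real holomorphic maps $\Theta$ and $\beta$ as follows.*

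*(a) $\Theta$ maps $U^-_\sigma$ into $\mathcal T\big(\pi(D)+B(7/|k|)\big)$, the map $\Theta-\mathrm{id}$ is periodic and bounded independently of $G$, and $D\Theta\,X=G\circ\Theta$.*

*(b) $\beta$ is defined on $U^+_\sigma$, $|\beta-\mathrm{id}|\le\sigma/4$, and $D\beta\,X=X^0\circ\beta$.*

*Proof.* **Linearizing coordinates for the model.** On $\mathcal T_{4\sigma}$, (7) gives $|W|^{\pm1}\ge be^{-t/4-1}$. Hence $|\Lambda|\le Ce^{t/4}$ and $|X^0-\omega|\le Ce^{-3t/4}$ there. By (6), $\Delta<e^{-4t}$ on $U^-_{4\sigma}$, and $|\Delta|<e^{-4t}$ on $U^0_{4\sigma}$.

At points of $\mathcal T_{4\sigma}$ with $|W|\le1$ we have $|w-b|\ge|W|/2\ge be^{-t/4}/6$. Together with the symmetric statement for $|W|\ge1$, this has two consequences.

- On $U^-_{4\sigma}$, $W\notin[-b,0)\cup(-\infty,-1/b]$. Indeed $W\in[-b,0)$ would give $0\le w\le b(1-e^{-t/4}/6)$, and hence $\Delta>e^{-4t}$.
- On $U^0_{4\sigma}$, $w$ is never a positive real number.

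By the first, the map
$$\psi(z)=z-iv\big(\operatorname{Log}(1+b/W)-\operatorname{Log}(1+bW)\big)$$
is real holomorphic on $U^-_{4\sigma}$, where $\operatorname{Log}$ is the principal branch. It satisfies
$$e^{ik\cdot\psi}=w,\qquad (D\psi)^{-1}=I+(\Lambda-1)\,v\otimes k,\qquad D\psi\,X^0=\omega.$$
In particular $|D\psi|\le C$ and $|(D\psi)^{-1}|\le Ce^{t/4}$.

We claim that
$$\operatorname{Im}\psi(U^-_{4\sigma})\subset\pi(D)+B(7/|k|). \tag{9}$$
Let $y=\operatorname{Im}z$, so that $k\cdot y=-\log|W|$. Then
$$\operatorname{Im}\psi=\pi(y)-\big(\log|w|+[k\cdot y]_c\big)v.$$
By symmetry we may assume $|W|\le1$. If $|W|\ge2b$, then $|w/W|\in[1/3,2]$ and $[k\cdot y]_c=k\cdot y$. If $|W|\le2b$, then $b/2\le|w|\le4b$ and $c-\log2\le[k\cdot y]_c\le c$. In both cases the coefficient of $v$ has modulus at most $2$. Since $|v|\le 2/|k|$, $\pi$ is $3$-Lipschitz and $4\sigma\le1/|k|$, (9) follows.

**A flow box on the overlap.** On $U^0_{4\sigma}$ define
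$$\tau=\frac{\operatorname{Log}(-w/b)}{i\kappa}\ \text{ where }|w|<1,\qquad\tau=\frac{\operatorname{Log}(-bw)}{i\kappa}\ \text{ where }|w|>1.$$
By the second consequence above, $\tau$ is holomorphic. It commutes with conjugation, and its derivative along $X^0$ is $1$. By (6), $|\tau|\le4e^{3t}$ and $|\operatorname{Im}\tau|\le e^{-t}$.

Let $\Phi_G^\tau$ be the complex-time flow of $G$ along the segment from $0$ to $\tau$, and put
$$\Xi(z)=\Phi_G^{\tau(z)}\big(\psi(z)-\tau(z)\omega\big).$$
Along this trajectory, the imaginary part stays within $|\omega|e^{-t}+4e^{3t-t^2}<1/|k|$ of $\operatorname{Im}\psi(z)$. By (7) and (9), the trajectory remains in $\mathcal T(D')$. Thus $\Xi$ is well defined and real holomorphic, and $|\Xi-\psi|\le4e^{3t-t^2}$. Since $\psi-\tau\omega$ is constant along $X^0$, we have $D\Xi\,X^0=G\circ\Xi$.

Let $z\in U^0_{3\sigma}$. By the bounds on $D\psi$ and Cauchy's estimates, $\psi$ is injective on the ball of radius $e^{-6t}$ about $z$, and the image of that ball contains the ball of radius $e^{-7t}$ about $\psi(z)$. So there is a real holomorphic map $\gamma$ on $U^0_{3\sigma}$ with
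$$\psi\circ\gamma=\Xi,\qquad|\gamma-\mathrm{id}|\le e^{4t-t^2}.$$
The pullback $\tilde G=\psi^*G$ on $U^-_{4\sigma}$ satisfies $\gamma^*\tilde G=X^0$ and $|\tilde G-X^0|\le e^{t-t^2}$.

**Gluing.** Lemma 3 gives maps $\alpha,\beta$ within $e^{Ct-t^2}$ of the identity, with $\gamma\circ\beta=\alpha$. On $U^0_\sigma$ we have $\alpha^*\tilde G=\beta^*\gamma^*\tilde G=\beta^*X^0$. Hence
$$X=\alpha^*\tilde G\ \text{ on }U^-_\sigma,\qquad X=\beta^*X^0\ \text{ on }U^+_\sigma$$
defines a real holomorphic field on $\mathcal T_\sigma$. Cauchy's estimates give $|X-X^0|\le e^{Ct-t^2}$, so $|X-\omega|\le e^{-t/2}$. Finally take $\Theta=\psi\circ\alpha$. ∎

### 5.4 End of the proof

For each $J$, start with $X_{J+1}^{(J)}=\omega$, and apply Lemma 4 for $j=J,J-1,\dots,1$, with $G=X^{(J)}_{j+1}$, to obtain $X_j^{(J)}$. This is possible because $e^{-t_{j+1}/2}\le e^{-t_j^2}$.

On $\mathbb T^n$, each map $\Theta$ is a local diffeomorphism homotopic to the identity, and hence a diffeomorphism. So $X_1^{(J)}$ is conjugate to $\omega$ and has rotation vector $\omega$.

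By Montel's theorem and a diagonal argument, the fields and maps converge along a subsequence $J\to\infty$. The limits $X_j,\Theta_j,\beta_j$ satisfy the conclusions of Lemma 4 with $G=X_{j+1}$. A weak limit of invariant measures shows that $X_1$ has rotation vector $\omega$. Moreover $|X_1-\omega|\le e^{-t_1/2}$ on $\mathcal T(B(s))$, where $s$ is fixed and $t_1$ is as large as we wish.

It remains to show that $X_1$ is not analytically linearizable. If it were, then for some $\rho>0$ the following statement would hold with $j=1$.

$(\mathrm L_j)$ *There is a real holomorphic map $h_j=\mathrm{id}+u_j$ from $\{|\operatorname{Im}\theta|<\rho\}$ into $\mathcal T(D_j)$, with $u_j$ periodic and $Lh_j=X_j\circ h_j$.*

We show that $(\mathrm L_j)$ implies $(\mathrm L_{j+1})$, with the same $\rho$. The image $\Omega$ of $h_j$ is path connected, meets $\mathbb T^n$, and is a union of complete real orbits of $X_j$.

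Suppose that $\Omega\not\subset U^-_\sigma$, in the notation of step $j$. Then $\Omega$ contains a path within $\{|\eta|\le\sigma/2\}$ that goes from $\eta=-\sigma/2$ to $\eta=\sigma/2$. Since $|\beta_j-\mathrm{id}|\le\sigma/4$, the function $\eta\circ\beta_j$ vanishes at some point $z$ of this path.

As long as the real orbit of $z$ remains in $U^+_\sigma$, the function $\eta\circ\beta_j$ remains zero on it. The orbit is then confined to $\mathcal T(D_j)\cap\{|\eta|\le\sigma/4\}$, which is a compact subset of $U^+_\sigma$. So it never leaves $U^+_\sigma$. Its image under $\beta_j$ is a complete real orbit of $X^0$ with $|w|=b^{\pm1}$. This contradicts $(*)$.

Hence $\Omega\subset U_\sigma^-$, and $h_{j+1}=\Theta_j\circ h_j$ satisfies $(\mathrm L_{j+1})$.

Finally, let $|y|<\rho$. The mean of $u_j$ over the torus $\operatorname{Im}\theta=y$ equals its mean over $\mathbb T^n$, which is real. So the mean of $\operatorname{Im}h_j$ over that torus is $y$, and $y\in D_j$ by convexity. Thus every $D_j$ contains $B(\rho)$, contrary to Lemma 2.

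So (v) fails. Together with Section 3, this proves Theorem B. ∎

## 6. Comparison with the Bruno condition

We prove Proposition C.

**The case $n=2$.** Assume (CB), and let $e$ be a unit vector orthogonal to $\omega$. A shortest vector of $R_\nu$ lies within $\exp(-2^\nu)/|\omega|$ of $\mathbb Re$. Hence $p_\nu(e)-p_{\nu+1}(e)\ge(2^\nu-1)/N_\nu$ for large $\nu$. Summing over $\nu$ gives the Bruno condition.

**Prescribing the resonances for $n\ge3$.** Let numbers $\delta_j\in(0,1]$ and infinite sets $\mathcal Q_j$ of primitive vectors of $\mathbb Z^2$ be given. We construct $\omega=(\alpha,1)$ and integer vectors $k_j=(q_j,0,\dots,0,l_j)$, with $q_j\in\mathcal Q_j$ growing as fast as we wish, such that
$$e^{-\delta_j|q_j|}<k_j\cdot\omega<2e^{-\delta_j|q_j|}, \tag{10}$$
and such that $|k\cdot\omega|>e^{-\sqrt{|k|}}$ for all but finitely many $k\notin\bigcup_j\mathbb Zk_j$. Such an $\omega$ is nonresonant.

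Suppose that a Diophantine vector $\omega^{j-1}$ has been chosen. Take $q_j\in\mathcal Q_j$ with $N=|q_j|$ very large, and choose $l_j$ so that $|k_j\cdot\omega^{j-1}|\le1$. Let $\Omega$ be the set of $(\alpha,1)$ that lie within $3/N$ of $\omega^{j-1}$ and satisfy (10) for this $j$. Replacing $\omega^{j-1}$ by a point of $\Omega$ changes the divisors with $|k|\le\log^4N$ by an arbitrarily small relative amount.

For $|k|>\log^4N$ and $k\notin\mathbb Zk_j$, the proportion of $\Omega$ on which $|k\cdot\omega|<2e^{-\sqrt{|k|}}$ is at most $CN^2e^{-\sqrt{|k|}}$. To see this, write $\hat k$ for the first $n-1$ coordinates of $k$.

- If $\hat k$ is not parallel to $\hat k_j$, its component orthogonal to $\hat k_j$ has length at least $1/N$. Vary $\alpha$ in that direction.
- Otherwise $k\cdot\omega=a\,k_j\cdot\omega+l$, with integers $a$ and $l\ne0$. This can be small only if $|a|e^{-\delta_jN}\ge1/4$. Vary $k_j\cdot\omega$.

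These proportions have sum less than $1$ when $N$ is large. Choose a Diophantine $\omega^j\in\Omega$ outside all the bad sets. If the $|q_j|$ grow fast enough, $\omega=\lim\omega^j$ has the stated properties.

This $\omega$ has simple resonances. Define $\nu_j$ by $k_j\in S_{\nu_j}$, so that $2^{\nu_j}\asymp\delta_j|q_j|$. For large $\nu$, the set $E_\nu$ is empty unless $\nu\in\{\nu_j-1,\nu_j\}$ for some $j$, and then $E_\nu\subset\mathbb Zk_j$. By Lemma 1(a), (CB) holds if and only if the system $(\{k_j\},\delta_j|q_j|)$ has size zero. Since $|k_j|\asymp|q_j|$, the Bruno condition fails if $\sum\delta_j=\infty$.

**A non-Bruno vector satisfying (CB).** Group the indices into consecutive blocks, the $i$-th of length $m_i+1$, where $m_i=\lceil\sqrt i\,\rceil$. In block $i$, put $\delta_j=1/(i(m_i+1))$, and let $\varphi_j$ run through the angles $\pi l/(m_i+1)$, $0\le l\le m_i$. Then $\sum\delta_j=\infty$. Set
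$$f_j(\varphi)=\delta_j\cos^{2m_i}(\varphi-\varphi_j).$$

The sum of the $f_j$ over block $i$ is the constant $i^{-1}4^{-m_i}\binom{2m_i}{m_i}\le i^{-5/4}$. Any partial sum within block $i$ has $C^2$ norm $O(m_i/i)$. So $\sum f_j$ converges in $C^2$.

Given $s>0$ and a large $j_0$, the $\pi$-periodic functions $F_j=s-\sum_{j_0\le l<j}f_l$ therefore satisfy $F_j>0$ and $F_j+F_j''>0$. Write $\xi'\in\mathbb R^2$ for the first two coordinates of $\xi$. Then
$$p_j(\xi)=|\xi'|\,F_j(\arg\xi')$$
is a decreasing sequence of seminorms bounded by $s|\cdot|$.

Let $\mathcal Q_j$ be the set of primitive $q$ with $f_j(\arg q)\ge\delta_j/2$. Then $p_j(k_j)-p_{j+1}(k_j)\ge\delta_j|q_j|/2$. So the resulting $\omega$ satisfies (CB).

**A comparable vector violating (CB).** Run the same construction simultaneously, with the same $\delta_j$ and with $q_j'=(\lfloor|q_j|\rfloor,1)$. This gives a vector $\omega'$ with $|k_j'|\asymp|k_j|$ and $k_j'\cdot\omega'\asymp k_j\cdot\omega$.

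Put $e=(1,0,\dots,0,-\omega_1')$. Then $k_j'-\lfloor|q_j|\rfloor e$ is bounded. Any decreasing sequence of seminorms with gain $\delta_j|q_j'|$ at $k_j'$ would thus satisfy $p_j(e)-p_{j+1}(e)\ge\delta_j-C/|q_j|$. The right side is not summable, so $\omega'$ violates (CB). ∎
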